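\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\R{\mathbb R}
\def\Dom{\mathcal D}
\def\Fn{\mathcal C}
\def\Vf{\mathcal V}
\def\Obs{\mathcal O}
\def\B{\mathscr B}
\def\Sym{\mathscr S}
\def\G{\mathscr G}
\def\la{\mathfrak a}
\def\bu{\mathbf u}
\def\bv{\mathbf v}
\def\bw{\mathbf w}
\def\br{\mathbf r}
\def\eps{\varepsilon}
\def\wT{{}^wT}
\def\ip#1#2{\langle #1,#2\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Waves on stratified spaces]{Wave propagation and the Poisson relation on stratified spaces with stationary domains}
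\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact stratified space of arbitrary depth with a wedge metric, singularities of waves travel along generalized broken geodesics. This holds for functions and for differential forms, with no Witt condition and no hypothesis on indicial roots. The domain is required to be stationary, as are the absolute and relative domains. We deduce the Poisson relation for the Hodge Laplacian: the wave trace is smooth away from zero and from the lengths of closed generalized geodesics, and zero is an isolated singularity. The results cover the wave equation and Maxwell's equations in arbitrary polyhedra. The proof uses neither a parametrix nor an induction on the depth.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the wave equation on compact stratified spaces, and with what it says about the spectrum of the Hodge Laplacian $\Delta$. For elliptic cone operators, Gil, Krainer, and Mendoza \cite{GKM,GKM2} expanded the trace of the resolvent to all orders in sectors that avoid the spectrum. Under Witt type conditions, resolvent and heat trace expansions in arbitrary depth are due to Hartmann, Lesch, and Vertman \cite{HLV} and to Albin and Gell-Redman \cite{AGR}. None of these expansions sees the singularities of $\Tr e^{-it\sqrt\Delta}$ at $t\neq0$, which carry the finer information about the eigenvalues. On a closed manifold those singularities lie at the lengths of closed geodesics \cite{Cha,DG}. We prove the corresponding statement, and the propagation theorem behind it, for stratified spaces of any depth.

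Let $X$ be a compact smoothly stratified space, possibly with boundary, with regular part $M$ and a wedge metric $g$, see Section~\ref{sec:Prelim}. Let $\Dom$ be a closed domain for the $L^2$ de Rham complex of $M$. It determines the selfadjoint operators $\Box=d^*d$ and $\Delta=d^*d+dd^*$ on $k$-forms. We consider the equation
\begin{equation}\label{Wave}
\partial_t^2u+\Box u=0 .
\end{equation}
For $k=0$ this is the scalar wave equation, and for $k=1$ it is Maxwell's equation. The Hodge wave equation splits into two equations of this type.

The phase space $\Sigma$ consists of the unit covectors of $M$ and the covectors of length at most one of the singular strata. A generalized geodesic is a curve in $\Sigma$ that keeps its tangential momentum when it meets a stratum, and may leave in any normal direction, see Definition~\ref{def:Geodesic}. The wave front set $\WF(u)$ is defined in Section~\ref{sec:Structure}. It records the positive frequencies of $u$; the negative ones are treated by reversing time.

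\begin{theorem}\label{Main1}
Suppose $\Dom$ is stationary in the sense of Definition~\ref{def:Stationary}. If $u$ solves \eqref{Wave} with square integrable Cauchy data, then $\WF(u)$ is contained in $\R\times\Sigma$ and is a union of graphs of generalized geodesics $\R\to\Sigma$.
\end{theorem}

\begin{theorem}\label{Main2}
Suppose $\Dom$ is stationary, and that $\Delta$ on $k$-forms has discrete spectrum with a polynomially bounded counting function. Then
\begin{equation*}
\operatorname{sing\,supp}\Tr e^{-it\sqrt\Delta}\subset\{0\}\cup\{\pm T: T\text{ is a period of a generalized geodesic}\},
\end{equation*}
and the trace is smooth in a punctured neighborhood of $t=0$.
\end{theorem}

The minimal and maximal domains of $d$ are stationary, and for them the spectral hypothesis holds in every degree. Indeed, \'Alvarez L\'opez and Calaza \cite{AC} proved that for iterated cone metrics both Laplacians are discrete, with $j$-th eigenvalue at least $cj^\theta$ for large $j$ and some $c,\theta>0$. This property is invariant under quasi-isometries, cf.\ \cite{BL}, and so holds for all wedge metrics. For $k=0$ it then holds for every $\Dom$, by the min-max principle. In particular, Theorem~\ref{Main2} is unconditional for the Dirichlet, Neumann, and Maxwell spectra of any compact polyhedron.

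Stationarity is the analogue, for the domain of $d$, of the dilation invariance required in \cite{GKM}. It asks that $\Dom$ be compatible with the flows of the vector fields tangent to the strata. These include the radial dilations.

\medskip
For smooth boundaries, propagation along generalized geodesics is the theorem of Melrose and Sj\"ostrand \cite{MS}, and the Poisson relation goes back to Andersson and Melrose \cite{AM}. After the work of Cheeger and Taylor \cite{CT} on product cones, isolated conic points were treated by Melrose and Wunsch \cite{MW}. In that case the Poisson relation is due to Wunsch \cite{Wu}, and the leading singularities of the trace were computed by Ford and Wunsch \cite{FW}. Melrose, Vasy, and Wunsch \cite{MVW} treated the scalar equation on spaces of depth one. For manifolds with corners, propagation was proved by Lebeau \cite{Leb} in the analytic category and by Vasy \cite{Va1} in the smooth one, and Vasy \cite{Va2} extended it to forms with a form domain contained in $H^1$.

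Smooth corners are modeled on orthants, so they include neither the apex of a square pyramid nor a vertex at which reentrant edges meet. To our knowledge, neither theorem above was known for general spaces of depth two or more, even on functions. Several of the papers just cited also keep track of Sobolev orders, and some show that diffracted waves gain regularity. We do not address these refinements.

\medskip
From \cite{MW,MVW,Va1} we take the use of the quadratic form, of regularity with respect to tangent vector fields, and of the radial field as a positive commutator. We do not construct escape functions adapted to the strata. Instead we attach to each point of phase space a convex set of velocities, namely those of approximate solutions concentrated there. One commutator estimate, the same at all points, shows that the wave front set is tangent to these sets. Hence it is a union of solutions of a differential inclusion. The geometry enters only when the velocities are computed, by a few integrations by parts that do not involve the structure of the link.

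The step from exterior normals to invariance is an idea of Bony, Brezis, and Sj\"ostrand, see \cite[Section~8.5]{Ho}. We use the version known in control theory as proximal aiming \cite[Chapter~4]{CLSW}. Our quantization is a Weyl calculus of several operators \cite{And}, built from flows as in \cite{AS}.

\medskip
Section~\ref{sec:Prelim} fixes the geometry and the domains. In Section~\ref{sec:Structure} we define the wave front set, state a semiclassical propagation theorem, and deduce the two theorems above. The proofs deferred there occupy the remaining sections. Section~\ref{sec:Velocities} computes the velocities, and Section~\ref{sec:Propagation} contains the commutator estimate.

\section{Preliminaries}\label{sec:Prelim}

\subsection*{Wedge geometry}
We use the description of smoothly stratified spaces in \cite[Section~2]{ALMP}, see also \cite{AGR}. The compact space $X$ is a finite union of manifolds, its strata. The strata of top dimension $n$ form a dense open set $M$, which we treat as one stratum. There is a compact manifold with corners $N$ and a continuous surjection $N\to X$ that identifies the interior of $N$ with $M$.

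Each point of a stratum $Y\ne M$ has a \emph{conic chart}. This is a neighborhood that is, as a stratified space, the product of a ball $B\subset Y$ and the cone over a compact smoothly stratified space $Z$, and whose preimage in $N$ is correspondingly diffeomorphic to
\begin{equation*}
B_y\times[0,1)_r\times N_Z .
\end{equation*}
Here $N_Z$ is the resolution of $Z$. We allow $\dim Z=0$, so $X$ may have a boundary.

Let $\Fn$ be the algebra of real continuous functions on $X$ that are smooth on $N$. In a conic chart they have the form $f_0(y)+rf_1$, with $f_1$ a smooth family in $\Fn(Z)$. Their differentials generate, over $C^\infty(N)$, the sections of the wedge cotangent bundle $\wT^*N$. In a conic chart this bundle is spanned by the $dy_j$, by $dr$, and by $r\cdot\wT^*N_Z$.

A \emph{wedge metric} is a smooth Euclidean structure $g$ on $\wT N$ such that every singular point has a conic chart in which
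\begin{equation}\label{Metric}
g=g_Y(y)+g_C(y)+rg'.
\end{equation}
Here $g_Y$ is a metric on $Y$, $g_C(y)$ is a smooth family of metrics on the cone, homogeneous of degree two under dilations, and $g'$ is a smooth section of $S^2(\wT^*N)$. The usual case is $g_C=dr^2+r^2g_Z(y)$. Examples are the general $c$-metrics of \cite{GKM} and, after blowing up all faces, Euclidean polyhedra and Riemannian manifolds with corners.

Let $\Vf$ be the space of smooth real vector fields on $N$ that are tangent to the boundary and map $\Fn$ to itself. Let $V\in\Vf$. Then $V$ has bounded length, and it induces a vector field $V_Y$ on each stratum by $V_Y(f|_Y)=(Vf)|_Y$. Since $L_Vdf=d(Vf)$, the Lie derivative $L_V$ preserves the smooth sections of $\wT^*N$. So the flow of $V$ acts by smooth automorphisms of this bundle.

In a conic chart, $\Vf$ contains $\partial_{y_j}$, $r\partial_r$, and $\Vf(Z)$, each multiplied by a cut-off function of $(y,r)$. It follows that finitely many elements of $\Vf$ generate, over $C^\infty(N)$, all smooth vector fields tangent to $\partial N$.

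Define the symmetric endomorphism $s_V$ of $\wT^*N$ by $(L_Vg^{-1})(\zeta,\zeta)=-2\ip{s_V\zeta}{\zeta}$, and extend it to forms as a derivation. Then
\begin{equation}\label{Strain}
L_V+L_V^*=2S_V,\qquad S_V=s_V-\tfrac12\operatorname{div}V,
\end{equation}
and $\operatorname{div}V$ is the trace of $s_V$ on covectors. The next lemma is all we need to know about the metric near a stratum.

\begin{lemma}\label{Local}
Let $p$ be a point of a stratum $Y$ of dimension $q$. There are $f_p,y_1,\dots,y_q\in\Fn$ and $V_1,\dots,V_q,R\in\Vf$ with the following properties. The function $f_p\ge0$ vanishes only at $p$. The $y_j$ are coordinates on $Y$ centered at $p$, with differentials orthonormal at $p$. Near $p$ we have $(V_j)_Y=\partial_{y_j}$ and $R_Y=0$. As a point of $M$ tends to $p$:
\begin{enumerate}[$(i)$]
\item $|V_j-\nabla y_j|\to0$, and $|V|\to0$ for every $V\in\Vf$ with $V_Y(p)=0$;
\item $\ip{s_Vdy_i}{dy_j}\to-\frac12(L_{V_Y}g_Y^{-1})(dy_i,dy_j)|_p$ for every $V\in\Vf$;
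\item on covectors, $s_R+\sum dy_j\otimes V_j\to1$, and $s_{R'}\to1$ for $R'=R+\sum y_jV_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y=M$, take cut-off coordinates and $R=0$. Otherwise take a chart as in \eqref{Metric}, and let $f_p=|y|^2+r^2$, $V_j=\partial_{y_j}$, and $R=r\partial_r$ near $p$. The first claim in $(i)$ is immediate from \eqref{Metric}. The second holds because $dr$ and the sections of $r\cdot\wT^*N_Z$ are $O(r)$ on any $V\in\Vf$. For $(ii)$, write
\begin{equation*}
(L_Vg^{-1})(dy_i,dy_j)=V\ip{dy_i}{dy_j}-\ip{d(Vy_i)}{dy_j}-\ip{dy_i}{d(Vy_j)} .
\end{equation*}
We have $\ip{dy_i}{dy_j}-g_Y^{ij}\in rC^\infty$ and $Vy_i=V_Yy_i+rf_1$, and $d(rf_1)$ is orthogonal to $dy_j$ up to $O(r)$. This gives $(ii)$. Finally, $L_Rg=2g_C+O(r)$ and $L_{y_jV_j}g=2dy_j^2+o(1)$, which gives $(iii)$.
\end{proof}

\subsection*{Generalized geodesics}
We call the elements of $\Obs_X=\Fn\sqcup\Vf$ \emph{observables}. They are functions on the disjoint union of the cotangent bundles of all strata: at $\eta\in T_p^*Y$, the value of $f$ is $f(p)$ and the value of $V$ is $\eta(V_Y)$. This embeds the union in $\R^{\Obs_X}$. Let $\Sigma$ be the set of those $\eta$ with $|\eta|\le1$, where $|\eta|=1$ is required if $Y=M$. The geodesic vector field $H_Y$ on $T^*Y$ acts on observables by
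\begin{equation*}
H_Yf=\ip{\eta}{d(f|_Y)},\qquad H_YV=-\tfrac12(L_{V_Y}g_Y^{-1})(\eta,\eta).
\end{equation*}
The following definition is modeled on \cite{Leb,Va1,MVW}.

\begin{definition}\label{def:Geodesic}
A \emph{generalized geodesic} is a curve $\gamma$ in $\Sigma$ along which every observable is Lipschitz, and such that, whenever $\gamma(t_0)\in T^*Y$:
\begin{enumerate}[$(i)$]
\item if $|\gamma(t_0)|=1$, then for every observable $a$ the function $a\circ\gamma$ is differentiable at $t_0$, with derivative $(H_Ya)(\gamma(t_0))$;
\item if $|\gamma(t_0)|<1$, then $\gamma(t)\notin T^*Y$ for all $t\ne t_0$ close to $t_0$.
\end{enumerate}
\end{definition}

Over $M$ such a curve is a geodesic of unit speed. It may glide along a stratum with unit tangential momentum. Otherwise it leaves the stratum at once.

\subsection*{Stationary domains}
A \emph{domain} is a graded space $\Dom=\bigoplus\Dom^k$ between the minimal and maximal $L^2$ domains of $d$ on $M$, closed in the graph norm, with $d\Dom\subset\Dom$. If $\Phi_s$ is the flow of $V\in\Vf$, let $K_s=\int_0^s\iota_V\Phi_{s'}^*\,ds'$. Then
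\begin{equation}\label{Cartan}
\Phi_s^*-1=dK_s+K_sd .
\end{equation}

\begin{definition}\label{def:Stationary}
The domain $\Dom$ is \emph{stationary} if it is preserved by multiplication by every $f\in\Fn$, and by the operators $K_s$ of every $V\in\Vf$.
\end{definition}

For example, let $\Gamma$ be a closed union of singular strata, and take the closure of those forms in the maximal domain that vanish near $\Gamma$. This domain is stationary, because the flows preserve each boundary face of $N$. The choices $\Gamma=\emptyset$ and $\Gamma=X\setminus M$ give the maximal and minimal domains. Other choices give mixed conditions.

From now on $\Dom$ is stationary. By \eqref{Cartan} it is preserved by $\Phi_s^*$. It is preserved by $df\wedge$, since $df\wedge u=d(fu)-f\,du$. If $u\in\Dom$ and $L_Vu\in L^2$, then $s^{-1}K_su$ converges in the graph norm as $s\to0$, again by \eqref{Cartan}. So in that case $\iota_Vu\in\Dom$ and $L_Vu=d\iota_Vu+\iota_Vdu$.

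\subsection*{Conormal regularity}
Fix the degree $k$, and let $h\in(0,1]$ be a parameter. For $u\in\Dom^k$ we write
\begin{equation*}
\bu=(u,h\,du),
\end{equation*}
a section of the complexification $\mathbf E$ of $(\Lambda^k\oplus\Lambda^{k+1})(\wT^*N)$. The same convention applies to $\bv$ and $\bw$. Let $H^j$ be the space of sections that remain in $L^2$ after applying up to $j$ operators $hL_V$, with $V$ in a fixed finite generating set. Its norm is denoted by $\|\cdot\|_j$. Norms without subscript are $L^2$ norms, and inner products are linear in the first slot. Let $P$ be the orthogonal projection onto the kernel of $d$ in $\Dom^k$.

\begin{lemma}\label{Conormal}
The following hold for all $j$, uniformly in $h$.
\begin{enumerate}[$(i)$]
\item $P$ is bounded on $H^j$.
\item If $u=(1+h^2\Box)^{-1}w$, then $\|\bu\|_j\le C\|w\|_j$.
\item If $u\in\Dom^k$, then $\|(1-P)u\|_{j+1}\le C\|\bu\|_j$.
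\end{enumerate}
Consequently, $\|\bu\|_j\le C_j\|u\|$ for $u$ in the spectral subspace of $h^2\Box$ for a fixed interval $(0,c]$.
\end{lemma}

\begin{proof}
Let $Q$ be the orthogonal projection onto a closed subspace $\mathcal K$ of $L^2$ that is invariant under all the flows. Let $\Phi$ be a composition of flows with times $s=(s_1,\dots,s_j)$. The inner product of $\Phi^*g$ is $\ip{E_s\,\cdot}{\cdot}$, where $E_s$ is a smooth family of smooth positive bundle maps. The operator $Q_s=\Phi^*Q(\Phi^*)^{-1}$ is the projection onto $\mathcal K$ that is orthogonal for this inner product. Thus $Q_s=(QE_s|_{\mathcal K})^{-1}QE_s$. This is smooth in $s$ in the operator norm, with bounds independent of $\mathcal K$. So all iterated commutators of $Q$ with the $L_V$ are bounded on $L^2$, and $Q$ and $[L_V,Q]$ are bounded on $H^j$.

Taking $Q=P$ gives $(i)$. Taking $\mathcal K=\{\bu:u\in\Dom^k\}$ gives $(ii)$, because then $Q(w,0)=\bu$. For $(iii)$, the operator $1-P_s$ annihilates $dK_su$. By \eqref{Cartan},
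\begin{equation*}
\Phi_s^*(1-P)u=(1-P_s)\Phi_s^*u=(1-P_s)(u+K_sdu).
\end{equation*}
Differentiation at $s=0$ gives $L_V(1-P)u=(1-P)\iota_Vdu-[L_V,P]u$, hence $(iii)$. The last claim follows because $(1-P)(1+h^2\Box)^{-1}$ maps $H^j$ to $H^{j+1}$.
\end{proof}

\section{Structure of the wave front set and of the wave trace}\label{sec:Structure}

We now work on $\R_t\times M$, and include $h\partial_t$ in the definition of $H^j$. The symbol $d$ still denotes the differential on $M$. A family of sections depending on $h$ is $O(h^s)$ if all its $H^j$ norms are. It is \emph{tempered} if it is $O(h^s)$ for some $s$. Integration by parts gives
\begin{equation}\label{Interpolation}
\|w\|_j^2\le C\|w\|\,\|w\|_{2j}.
\end{equation}
Let $\G$ be the closed subspace of $L^2(\R\times M;\mathbf E)$ consisting of the $\bv$ with $v\in L^2(\R;\Dom^k)$. Let $\B$ be the algebra generated by $h$, $h\partial_t$, the $hL_V$, and the smooth endomorphisms of $\mathbf E$ over $N$.

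\subsection*{Quantization}
We add two observables, $\Obs=\Obs_X\cup\{t,\tau\}$, and define operators on sections of $\mathbf E$ by
\begin{equation*}
A_f=\begin{pmatrix}f&0\\ h\,df\wedge&f\end{pmatrix},\qquad A_V=\frac hiL_V,\qquad A_t=t,\qquad A_\tau=ih\partial_t .
\end{equation*}
For $a,a'\in\Obs$ and $T\in\B$, the operators $[A_a,A_{a'}]$, $[A_a,T]$, and $A_a^*-A_a$ belong to $h\B$.

A \emph{list} is a finite subset $\la$ of $\Obs$. For $\xi\in\R^\la$ let $U(\xi)=\exp(i\sum\xi_aA_a)$. This is the product of a translation and a modulation in $t$ with the operator
\begin{equation*}
e^{i\phi}\begin{pmatrix}1&0\\ ih\,d\phi\wedge&1\end{pmatrix}\Phi_1^*,\qquad \phi=\int_0^1\Big(\sum\xi_ff\Big)\circ\Phi_s\,ds,
\end{equation*}
where $\Phi_s$ is the flow of $h\sum\xi_VV$. So $U(\xi)$ and its adjoint are bounded on each $H^j$, uniformly for $|\xi|\le C/h$. Moreover $U(\xi)$ preserves $\G$, since the flows do and the $A_f$ are bounded operators preserving $\G$.

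Let $\hat Z=(\R\cup\{\infty\})^{\Obs}$, a compact space with coordinates $z_a$. Let $\Sym$ be the algebra of real functions on $\hat Z$ that depend on finitely many coordinates and that, near each point, are smooth functions of coordinates finite at that point. It contains partitions of unity subordinate to any open cover. Each $b\in\Sym$ is a constant plus finitely many $C_c^\infty$ functions of lists. Hence $b(z)=\int e^{i\xi\cdot z}d\nu(\xi)$ for a unique complex measure $\nu$ on some $\R^\la$, all of whose moments are finite. Define
\begin{equation*}
\Op(b)=\int_{|\xi|\le1/h}U(\xi)\,d\nu(\xi).
\end{equation*}
This does not depend on the list. It preserves $\G$ and is uniformly bounded on each $H^j$, and $\Op(1)=1$. Since the $A_a$ are triangular, $\Op(b)$ also acts on $k$-forms, through its first component.

For a closed set $S\subset\hat Z$, let $\Psi(S)$ consist of the families $B$ with the following property. For every $L$ there is a finite sum $\sum T_i\Op(c_i)$, with $T_i\in\B$ and $\supp c_i\subset S$, whose difference from $B$ maps some $H^{j'}$ to any given $H^j$ with norm $O(h^L)$.

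\begin{lemma}\label{Calculus}
Let $b,c\in\Sym$ and $T\in\B$, and let $S=\supp b$.
\begin{enumerate}[$(i)$]
\item $[\Op(b),T]$ and $\Op(b)^*-\Op(b)$ belong to $h\Psi(S)$.
\item $\Op(b)\Op(c)-\Op(bc)\in h\Psi(S\cap\supp c)$.
\item If $a\ne t$ and $z_a$ is finite on $S$, then $A_a\Op(b)-\Op(z_ab)\in h\Psi(S)$.
\item $\Op(b)^*T-T\Op(b)-\sum_a(A_a^*T-TA_a)\Op(\partial_ab)\in h^2\Psi(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a family $W(\xi)$, $|\xi|\le C/h$, expandable if there are polynomials $W_i(\xi)$ with coefficients in $\B$ such that, for all $j,L$ and suitable $j'$,
\begin{equation*}
\Big\|\Big(W(\xi)-\sum_{i<L}h^iW_i(\xi)\Big)w\Big\|_j\le Ch^L\langle\xi\rangle^{j'}\|w\|_{j'} .
\end{equation*}
Products of expandable families are expandable. Consider
\begin{equation*}
U(s\xi)TU(-s\xi),\qquad U(-s\xi)^*TU(-s\xi),\qquad U(s\xi)A_aU(-s\xi)-A_a .
\end{equation*}
Each derivative in $s$ produces a factor $h$, by the commutation relations above. By Taylor's formula, these families are expandable uniformly for $s\in[0,1]$, with coefficients polynomial in $s$. Their leading terms are $T$, $T$, and $0$. The next term of the second family is $is\sum\xi_a(A_a^*T-TA_a)$.

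It follows that $W(s)=U(s\xi)U(s\xi')U(-s(\xi+\xi'))$ satisfies $W'=hQ(s)W$ with $Q(s)$ expandable in $(\xi,\xi')$. Iterating the corresponding integral equation shows that $W(1)$ is expandable, with leading term $1$. Also, by Duhamel's formula, $\partial_{\xi_a}U(\xi)=i\int_0^1U(s\xi)A_aU(-s\xi)\,ds\;U(\xi)$.

We have thus written each of $U(\xi)T$, $U(-\xi)^*T$, $U(\xi)U(\xi')$, and $\partial_{\xi_a}U(\xi)$ as an expandable family times $U(\xi)$ or $U(\xi+\xi')$. Now integrate against the measures of $b$ and $c$. Multiplication of $\nu$ by $i\xi_a$ corresponds to $\partial_ab$, which does not enlarge the support, and convolution of measures corresponds to the product of symbols. Since $b$ is real, $\Op(b)^*=\int U(-\xi)^*d\nu(\xi)$. For $(iii)$, integrate by parts in $\xi_a$. The truncation at $|\xi|=1/h$ causes errors $O(h^\infty)$.
\end{proof}

Let $\bu$ be a tempered family of sections of $\mathbf E$, and let $O\subset\hat Z$ be open. We say that $\bu=O(h^s)$ \emph{on} $O$ if $\Op(b)\bu=O(h^s)$ for all $b\in\Sym$ supported in $O$. By partitions of unity this is a local property. The complement of the largest open set on which $\bu=O(h^\infty)$ is the compact set $\WF(\bu)\subset\hat Z$.

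\begin{corollary}\label{Estimates}
Let $\bu=O(h^s)$ on $O$, and let $\beta,\beta'\in\Sym$ be supported in $O$.
\begin{enumerate}[$(i)$]
\item If $S\subset O$ and $B\in\Psi(S)$, then $B\bu=O(h^s)$ and $\ip{B\bu}{\bu}=O(h^{2s})$.
\item $\ip{T\Op(\beta\beta')\bu}{\bu}=\ip{T\Op(\beta)\bu}{\Op(\beta')\bu}+O(h^{2s+1})$ for $T\in\B$.
\item Let $e$ be a smooth real function of finitely many coordinates that are finite on $O$, with $|e|<\eps$ on $\supp\beta$. Then
\[ \|\Op(e\beta)\bu\|\le\eps\|\Op(\beta)\bu\|+Ch^{s+1/2}. \]
\item If $\|\Op(\beta)\bu\|=O(h^{s+1/2})$, then $\bu=O(h^{s+1/4})$ on $\{\beta\ne0\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim in $(i)$ follows from the definitions. For the second, take $c\in\Sym$ supported in $O$ and equal to $1$ near $S$. By Lemma~\ref{Calculus}, $\ip{B\bu}{\bu}=\ip{B\bu}{\Op(c)\bu}+O(h^\infty)$. Part $(ii)$ follows from $(i)$ and the lemma. For $(iii)$, put $e'=(\eps^2-e^2)^{1/2}$. By $(ii)$,
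\begin{equation*}
\|\Op(e\beta)\bu\|^2+\|\Op(e'\beta)\bu\|^2=\eps^2\|\Op(\beta)\bu\|^2+O(h^{2s+1}).
\end{equation*}
In $(iv)$, \eqref{Interpolation} gives $\Op(\beta)\bu=O(h^{s+1/4})$. If $\supp b\subset\{\beta\ne0\}$, then $\Op(b)\bu=\Op(b/\beta)\Op(\beta)\bu+O(h^{s+1})$.
\end{proof}

\subsection*{Packets and rays}
Let $G=\operatorname{diag}(-A_\tau^2,1)\in\B$. For $\bu\in\G$ and $\br=(r,0)$, the equation $h^2(\partial_t^2+\Box)u=r$ reads
\begin{equation}\label{Weak}
\ip{G\bu}{\bw}=\ip{\br}{\bw}\quad\text{for all }\bw\in\G .
\end{equation}
Put $G_a=(2ih)^{-1}(A_a^*G-GA_a)$ and $J_a(v)=\ip{G_a\bv}{\bv}$. Each $G_a$ is symmetric, and is a polynomial of degree at most two in $A_\tau$ whose coefficients are bounded bundle maps. Using \eqref{Strain} we find
\begin{equation}\label{Currents}
\begin{gathered}
J_t(v)=\ip{A_\tau v}{v},\qquad J_\tau(v)=0,\qquad J_f(v)=\operatorname{Im}\ip{h\,dv}{df\wedge v},\\
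J_V(v)=\ip{S_Vh\,dv}{h\,dv}-\ip{S_VA_\tau v}{A_\tau v}.
\end{gathered}
\end{equation}
From here on all lists contain $t$ and $\tau$.

\begin{definition}
Let $z\in\R^\la$ with $z_\tau\in[\frac12,2]$, and let $0<\eps\le\frac1{10}$. An \emph{$\eps$-packet at $z$} consists of a number $h\le\eps$ and a nonzero $\bv\in\G$, lying in every $H^j$, such that
\begin{align}
\|(A_a-z_a)\bv\|&\le\eps\|\bv\| &&\text{for } a\in\la\setminus\{t\},\label{P1}\\
|\ip{h\,dv}{h\,dw}-z_\tau^2\ip vw|&\le\eps\|\bv\|\|\bw\| &&\text{for all } \bw\in\G.\label{P2}
\end{align}
Its \emph{velocity} is $(J_a(v)/\|v\|^2)_{a\in\la}$. Let $F_{\la,\eps}(z)$ be the closed convex hull of the velocities of all $\eps$-packets at $z$, and let $F_\la(z)=\bigcap_\eps F_{\la,\eps}(z)$.
\end{definition}

Taking $w=v$ in \eqref{P2} gives $\|\bv\|^2\le6\|v\|^2$. So the $a$-component of a velocity is bounded by a constant $C_a$ independent of the list. The sets $F_\la(z)$ are compact and convex, possibly empty, and independent of $z_t$. Their elements have $t$-component $z_\tau$ and $\tau$-component $0$. If $\la\subset\la'$, then $F_{\la'}$ projects into $F_\la$. Finally,
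\begin{equation}\label{usc}
F_{\la,\eps}(z')\subset F_{\la,\eps+4|z-z'|}(z),
\end{equation}
so $F_\la$ has closed graph.

Let $z(\cdot)$ be a Lipschitz solution of $\dot z\in F_\la(z)$, in the almost everywhere sense. By \eqref{usc}, at \emph{every} time $t_0$, all limit points of its difference quotients lie in $F_\la(z(t_0))$. For the same reason, a uniform limit of solutions is a solution. So is a uniform limit of curves whose derivatives belong to $F_\la$ at points at vanishing distance from the curves.

\begin{definition}
A \emph{ray} is a curve $\gamma$ in $\R^{\Obs_X}$ such that, for every list $\la$, the projection of $t\mapsto(t,1,\gamma(t))$ to $\R^\la$ is a Lipschitz solution of $\dot z\in F_\la(z)$. Here $1$ is the value of $\tau$. We call $\{(t,1,\gamma(t))\}\subset\hat Z$ the graph of $\gamma$.
\end{definition}

Time translates and concatenations of rays are rays. The following two results are proved in Sections~\ref{sec:Velocities} and~\ref{sec:Propagation}, respectively.

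\begin{proposition}\label{Rays}
Every ray is a generalized geodesic. There is $T_0>0$ such that no ray satisfies $\gamma(0)=\gamma(T)$ with $0<T<T_0$.
\end{proposition}

\begin{theorem}\label{Semiclassical}
Let $\bu\in\G$ and $\br$ be tempered families satisfying \eqref{Weak}. Then every point of $\WF(\bu)\setminus\WF(\br)$ with $t$ finite and $\tau=1$ lies on the graph of a ray, and this graph is contained in $\WF(\bu)$. In each direction of time, the ray continues forever or ends at a point of $\WF(\br)$.
\end{theorem}

\subsection*{The wave equation}
Let $u$ solve \eqref{Wave} with Cauchy data $u_0,u_1\in L^2$. Take $\chi\in C_c^\infty((0,\infty))$ equal to $1$ near $1$, and $\theta\in C_c^\infty(\R)$. Put
\begin{equation*}
u_h=\theta(t)\chi(A_\tau)u=\tfrac12\theta(t)e^{-it\sqrt\Box}\chi(h\sqrt\Box)(u_0+i\Box^{-1/2}u_1).
\end{equation*}
By Lemma~\ref{Conormal}, $\bu_h$ is tempered. We say that $(t_0,\rho)\in\WF(u)$ if $(t_0,1,\rho)\in\WF(\bu_h)$ for $\theta$ equal to $1$ near $t_0$. By Lemma~\ref{Calculus} the choices do not matter.

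\begin{remark}
For a list of cut-off coordinate functions and coordinate vector fields on $M$, $\Op(b)$ is locally the usual Weyl quantization. So over $M$ we recover the usual wave front set. If $\WF(u)$ has no point over some time $t_0$, then by compactness $\chi(h\sqrt\Box)(u_0+i\Box^{-1/2}u_1)$ is $O(h^\infty)$ for $\chi$ supported near $1$. The positive frequency part of $u$ then lies in the domain of every power of $\Box$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{Main1}]
The family $u_h$ satisfies \eqref{Weak} with a tempered source supported where $\theta'\ne0$. Apply Theorem~\ref{Semiclassical} with $\theta=1$ on larger and larger intervals, and then Proposition~\ref{Rays}.
\end{proof}

\subsection*{The wave trace}
\begin{proof}[Proof of Theorem~\ref{Main2}]
The nonzero spectrum of $\Delta$ in degree $k$ is the union of those of $\Box$ in degrees $k$ and $k-1$. So it suffices to treat $\sum_je^{-it\mu_j}$, where the $\mu_j$ are the positive eigenvalues of $\sqrt\Box$. A ray with $\gamma(0)=\gamma(T)$ continues periodically. By Proposition~\ref{Rays} and complex conjugation, it is enough to prove smoothness near any $T>0$ for which there is no such ray.

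Let $\mathcal R_\delta$ be the set of pairs (end point, initial point) of rays whose duration differs from $T/2$ by at most $2\delta$. Along rays each observable is bounded and Lipschitz, with uniform constants, and limits of rays are rays. By the theorems of Arzel\`a--Ascoli and Tychonoff, $\mathcal R_\delta$ is compact, and $\bigcap_{\delta>0}\mathcal R_\delta=\mathcal R_0$. Since rays can be concatenated, $\mathcal R_0$ is disjoint from its transpose. Fix $\delta<T/4$ so small that $\mathcal R_\delta$ is too. Then there is a finite partition of unity $b_l\in\Sym$, independent of $t$ and $\tau$, such that for all $l,l'$ one of the sets
\begin{equation*}
\supp b_l\times\supp b_{l'},\qquad\supp b_{l'}\times\supp b_l
\end{equation*}
is disjoint from $\mathcal R_\delta$. Let $B_l=\Op(b_l)$, acting on $k$-forms on $M$. Then $\sum B_l=1$.

Take a nonzero even function $\psi\ge0$ in $C_c^\infty((-\delta,\delta))$. Put $\psi_1=\psi(\cdot-T/2)$, $\Theta=\psi_1*\psi$, and
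\begin{equation*}
W=\int\Theta(t)e^{it/h}\,\frac{\sin t\sqrt\Box}{\sqrt\Box}\,dt .
\end{equation*}
Let $\Pi$ be the spectral projection of $\sqrt\Box$ for $(0,2/h]$. Its rank is polynomially bounded in $1/h$, and $\|W-W\Pi\|=O(h^\infty)$. We claim that
\begin{equation}\label{Claim}
\|B_lWB_{l'}\Pi\|=O(h^\infty)\quad\text{if }(\supp b_l\times\supp b_{l'})\cap\mathcal R_\delta=\emptyset .
\end{equation}

For each $h$ choose a unit vector $\phi$ in the range of $\Pi$ at which the norm is attained. Let
\begin{equation*}
r=\psi(t)e^{-it/h}B_{l'}\phi,\qquad u(t)=h^{-2}\int_{-\infty}^t\frac{\sin((t-s)\sqrt\Box)}{\sqrt\Box}\,r(s)\,ds .
\end{equation*}
By Lemma~\ref{Conormal}, $\br=O(1)$. By Lemma~\ref{Calculus}, $\WF(\br)$ lies where $t\in\supp\psi$ and over $\supp b_{l'}$.

We check that $\bu$ is tempered on bounded time intervals. Time derivatives can be moved onto $r$, so all $(h\partial_t)^iu$ are $O(h^{-2})$ in $L^2$. The part $Pu=h^{-2}\int_{-\infty}^t(t-s)Pr(s)\,ds$ is $O(h^{-2})$ in every $H^j$, by Lemma~\ref{Conormal}$(i)$. Also $(1+h^2\Box)u=r+(1+A_\tau^2)u$. Parts $(ii)$ and $(iii)$ of that lemma now show, by induction on $j$, that $u$, $\bu$, and all their $h\partial_t$ derivatives are $O(h^{-2})$ in $H^j$.

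Multiply $u$ by a cut-off in time equal to $1$ for $t\le T$, and apply Theorem~\ref{Semiclassical}. Consider a point of $\WF(\bu)$ with $t\in\supp\psi_1$ and $\tau=1$. Since $u=0$ for $t<-\delta$, the backward ray through this point must end in $\WF(\br)$. So the point does not lie over $\supp b_l$. By compactness, $\Op(c\,b_l)\bu=O(h^\infty)$ for some $c(t,\tau)$ equal to $1$ near $\supp\psi_1\times\{1\}$. Up to $O(h^\infty)$, this operator is $\Op(c)\Op(b_l)$, and $\Op(c)^*$ fixes the function $\psi_1(t)e^{-it/h}$. Therefore
\begin{equation*}
B_lWB_{l'}\phi=h^2\int\psi_1(t)e^{it/h}B_lu(t)\,dt=O(h^\infty),
\end{equation*}
which proves \eqref{Claim}.

Now write $\Tr(W^2\Pi)=\sum_{l,l'}\Tr(B_lW\Pi B_{l'}\Pi W)$. Each term is symmetric in $l$ and $l'$, by cyclicity of the trace. So each is $O(h^\infty)$, by \eqref{Claim} and the bound on the rank of $\Pi$. On the other hand, with $\lambda=1/h$ and $\check\Theta(\lambda)=\int\Theta(t)e^{it\lambda}dt$,
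\begin{equation*}
\Tr(W^2\Pi)=-\tfrac14\sum_j\mu_j^{-2}\check\Theta(\lambda-\mu_j)^2+O(\lambda^{-\infty}).
\end{equation*}
The sum is the Fourier transform of $(\Theta*\Theta)(t)\sum_j\mu_j^{-2}e^{-it\mu_j}$. We have shown that it decays rapidly as $\lambda\to+\infty$, and it obviously does so as $\lambda\to-\infty$. Since $(\Theta*\Theta)(T)>0$, the distribution $\sum_j\mu_j^{-2}e^{-it\mu_j}$ is smooth near $T$. Differentiate twice.
\end{proof}

\section{Velocities of packets}\label{sec:Velocities}

We use the notation of Lemma~\ref{Local}. For $\rho\in\R^{\Obs_X}$, we write $F_\la(\rho)$ for the value of $F_\la$ at the projection of $(0,1,\rho)$.

\begin{proposition}\label{Velocities}
Suppose $F_\la(\rho)\ne\emptyset$ for every list $\la$. Then $\rho$ is a point $\eta\in T_p^*Y$ of $\Sigma$, and:
\begin{enumerate}[$(i)$]
\item for all sufficiently large lists, the $R$-component of $F_\la(\rho)$ is $1-|\eta|^2$;
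\item if $|\eta|=1$ and $a\in\Obs_X$, then for all sufficiently large lists the $a$-component of $F_\la(\rho)$ is $(H_Ya)(\eta)$.
\end{enumerate}
Moreover, let $p\in X$ and $\la=\{t,\tau,f_p,R'\}$. If $z_\tau=1$ and $z_{f_p}=0$, then every element of $F_\la(z)$ has $R'$-component $1$.
\end{proposition}

\begin{proof}
For $f_1,\dots,f_m\in\Fn$, the existence of packets and \eqref{P1} show that $\sum(f_i-\rho_{f_i})^2$ has minimum zero on $X$. By compactness there is $p\in X$ with $\rho_f=f(p)$ for all $f\in\Fn$. Let $Y$ be its stratum.

Take a list containing $f_p$, the $V_j$, and any given $V\in\Vf$. Consider any sequence of $\eps$-packets at $\rho$ with $\eps\to0$ and $\|v\|=1$. Put $w=h\,dv$, and write $\approx$ for equality up to terms that tend to zero, in norm where appropriate. It suffices to compute the limits of the $J_a(v)$.

By \eqref{P1}, $f_p\bv\approx0$. Hence any bounded bundle map whose norm tends to zero at $p$ gives a negligible term when applied to $v$ or $w$. Also $A_\tau v\approx v$. By \eqref{P2},
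\begin{equation}\label{Test}
\ip{w}{h\,d\phi}\approx\ip v\phi
\end{equation}
for every sequence $\phi\in L^2(\R;\Dom^k)$ with $\phi$ and $h\,d\phi$ bounded. Taking $\phi=v$ gives $\|w\|\approx1$.

By stationarity, $\iota_Vv$ takes values in $\Dom$. By \eqref{P1},
\begin{equation}\label{Lie}
h\,d\iota_Vv+\iota_Vw=hL_Vv\approx i\rho_Vv .
\end{equation}
In particular $\phi=h\,d\iota_Vv$ is bounded. It is closed, so \eqref{Test} gives $\ip v\phi\approx0$. Pairing \eqref{Lie} with $v$, we obtain
\begin{equation}\label{Momentum}
\ip{\iota_Vw}{v}\approx i\rho_V .
\end{equation}
Put $\eta_j=\rho_{V_j}$ and $\eta=\sum\eta_jdy_j$. We regard $\eta$ both as an element of $T_p^*Y$, of length $|\eta|$, and as a $1$-form on $M$. If $V_Y(p)=\sum c_j\partial_{y_j}$, then $|V-\sum c_jV_j|\to0$ at $p$, by Lemma~\ref{Local}$(i)$. So \eqref{Momentum} gives $\rho_V=\sum c_j\eta_j$. Thus $\rho=\eta$.

Since $|V_j-\nabla y_j|\to0$, \eqref{Momentum} also gives
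\begin{equation}\label{Overlap}
\ip{w}{i\eta\wedge v}\approx|\eta|^2 .
\end{equation}
Together with $\|\eta\wedge v\|^2+\|\iota_\eta v\|^2\approx|\eta|^2$, this yields
\begin{equation}\label{Defect}
\|w-i\eta\wedge v\|^2+\|\iota_\eta v\|^2\approx1-|\eta|^2 .
\end{equation}
In particular $|\eta|\le1$.

Let $\mathsf n=\sum dy_j\wedge\iota_{V_j}$. Then $\mathsf nv$ takes values in $\Dom^k$, and by \eqref{Lie},
\begin{equation*}
h\,d(\mathsf nv)=-\sum dy_j\wedge h\,d\iota_{V_j}v\approx\mathsf nw-i\eta\wedge v .
\end{equation*}
Using $\phi=\mathsf nv$ in \eqref{Test}, and then \eqref{Overlap}, we get
\begin{equation*}
\ip{w}{\mathsf nw}-\ip{v}{\mathsf nv}\approx|\eta|^2 .
\end{equation*}
By Lemma~\ref{Local}$(iii)$, on forms of degree $l$ the map $S_R$ is asymptotic at $p$ to $l-\mathsf n-\frac12(n-\dim Y)$. Since $w$ has degree $k+1$ and $v$ has degree $k$, and $\|w\|\approx\|v\|=1$, formula \eqref{Currents} gives
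\begin{equation*}
J_R(v)\approx\ip{S_Rw}{w}-\ip{S_Rv}{v}\approx1-|\eta|^2 .
\end{equation*}
This is $(i)$. If $Y=M$, then $R=0$ and therefore $|\eta|=1$. So $\eta\in\Sigma$ in all cases. The last assertion of the proposition follows in the same way: $S_{R'}$ is asymptotic to $l-n/2$, and only $f_p\bv\approx0$, $A_\tau v\approx v$, and $\|w\|\approx1$ are needed.

Suppose now that $|\eta|=1$. By \eqref{Defect}, $w\approx i\eta\wedge v$ and $\iota_\eta v\approx0$. For a real $1$-form $\alpha$ and a $k$-form $v'$ we have the pointwise identity
\begin{equation*}
\ip{\alpha\wedge v'}{\eta\wedge v}=\ip\alpha\eta\ip{v'}v-\ip{\iota_\eta v'}{\iota_\alpha v}.
\end{equation*}
With $\alpha=df$ and $v'=v$ it gives
\begin{equation*}
J_f(v)\approx\int\ip{df}{\eta}|v|^2\approx\sum\eta_j(V_jf)(p)=(H_Yf)(\eta).
\end{equation*}
Next, $S_V(\eta\wedge v)=(s_V\eta)\wedge v+\eta\wedge S_Vv$. Apply the identity to both terms. The second contributes $\ip{S_Vv}{v}$, which cancels the last term of $J_V$ in \eqref{Currents}. Hence
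\begin{equation*}
J_V(v)\approx\int\ip{s_V\eta}{\eta}|v|^2\approx(H_YV)(\eta),
\end{equation*}
by Lemma~\ref{Local}$(ii)$. This proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Rays}]
Let $\gamma$ be a ray. At every time $t_0$ and for every list, the limit points of the difference quotients lie in $F_\la(\gamma(t_0))$. In particular these sets are nonempty, so $\gamma(t_0)$ is a point $\eta\in T_p^*Y$ of $\Sigma$. If $|\eta|=1$, Proposition~\ref{Velocities}$(ii)$ gives condition $(i)$ of Definition~\ref{def:Geodesic}.

If $|\eta|<1$, the observable $R$ vanishes at $\gamma(t_0)$ and has derivative $1-|\eta|^2>0$ there. So it is nonzero at nearby times. But $R$ vanishes on $T^*Y$ near $p$, and the base point of $\gamma$ is continuous. This gives condition $(ii)$.

For the second claim we use the last assertion of Proposition~\ref{Velocities}. The observable $R'$ is bounded on $\Sigma$, and $F_\la$ has closed graph. So for each $p$ there is $\delta_p>0$ such that $R'$ increases strictly along any ray that stays in $\{f_p<2\delta_p\}$. Finitely many of the sets $\{f_p<\delta_p\}$ cover $X$, and each $f_p$ is uniformly Lipschitz along rays. Therefore every sufficiently short ray stays in one of the sets $\{f_p<2\delta_p\}$, and cannot close up.
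\end{proof}

\section{Propagation along rays}\label{sec:Propagation}

Throughout this section $\bu$ and $\br$ are as in Theorem~\ref{Semiclassical}. We first show that localizing $\bu$ produces a packet, unless the result is smaller than expected.

\begin{lemma}\label{Dichotomy}
Let $z^0\in\R^\la$ with $z^0_\tau\in[\frac12,2]$. Let $O\subset\hat Z$ be an open set, disjoint from $\WF(\br)$, on which $|z_a-z_a^0|<\eps/10$ for all $a\in\la\setminus\{t\}$. Suppose $\bu=O(h^s)$ on $O$, and let $\bv=\Op(\beta)\bu$ with $\supp\beta\subset O$. Then there is $C$ such that, for each $h\le\eps$, either $\|\bv\|\le Ch^{s+1/2}$ or $\bv$ is an $\eps$-packet at $z^0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Calculus}$(iii)$ and Corollary~\ref{Estimates}$(iii)$, the quantities $\|(A_a-z_a^0)\bv\|$, $a\ne t$, and $\|(A_\tau^2-(z_\tau^0)^2)\bv\|$ are at most $\frac\eps2\|\bv\|+Ch^{s+1/2}$. Let $\bw\in\G$. By Lemma~\ref{Calculus}$(i)$, $G\bv=\Op(\beta)^*G\bu+O(h^{s+1})$. Since $\Op(\beta)\bw\in\G$, equation \eqref{Weak} gives
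\begin{equation*}
\ip{G\bv}{\bw}=\ip{\Op(\beta)^*\br}{\bw}+O(h^{s+1})\|\bw\|=O(h^{s+1})\|\bw\| .
\end{equation*}
So \eqref{P1} and \eqref{P2} hold once $\|\bv\|$ exceeds a suitable multiple of $h^{s+1/2}$.
\end{proof}

\begin{lemma}\label{Finite}
If $z^0\in\WF(\bu)\setminus\WF(\br)$, with $z^0_t$ finite and $z^0_\tau\in[\frac12,2]$, then all coordinates of $z^0$ are finite.
\end{lemma}

\begin{proof}
Suppose $z_a^0=\infty$ for some $a\in\Obs_X$. Let $\psi\in C_c^\infty((-1,1))$ with $\psi(0)=1$, and put $c=\psi(z_a/K)$. Choose a neighborhood $O$ of $z^0$ on which $|z_a|>K$, and to which Lemma~\ref{Dichotomy} applies with $\la=\{t,\tau\}$. We will fix $K$ and $\eps$ below. Suppose $\bu=O(h^s)$ on $O$, and let $\bv=\Op(\beta)\bu$ with $\supp\beta\subset O$. Then $\Op(c)v=O(h^\infty)$.

If $\bv$ is an $\eps$-packet, then \eqref{P2} with $w=Pv$ gives $\|Pv\|\le4\eps\|\bv\|$. For $v'=(1-P)v$, Lemma~\ref{Conormal}$(iii)$ gives $\|A_av'\|\le C\|\bv\|$. Hence $\|(U(\xi)-1)v'\|\le C|\xi|\|\bv\|$ for $|\xi|\le1/h$, where $U(\xi)=e^{i\xi A_a}$. Integrating against the measure of $c$, we get
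\begin{equation*}
\|v'-\Op(c)v'\|\le CK^{-1}\|\bv\|+O(h^\infty).
\end{equation*}
The norm of $\Op(c)$ is bounded independently of $K$. Therefore
\begin{equation*}
\|\bv\|\le\sqrt6\,\|v\|\le C(\eps+K^{-1})\|\bv\|+O(h^\infty),
\end{equation*}
with $C$ independent of $\eps$, $K$, $s$, and $\beta$. Fix $\eps$ and $K$ so that $C(\eps+K^{-1})\le\frac12$. In both cases of Lemma~\ref{Dichotomy} we then have $\|\bv\|=O(h^{s+1/2})$. By Corollary~\ref{Estimates}$(iv)$, $\bu=O(h^{s+1/4})$ on $O$. Since $\bu$ is tempered, induction gives $z^0\notin\WF(\bu)$, a contradiction.
\end{proof}

We come to the commutator estimate. Subsets of $\R^\la$ are identified with their preimages in $\hat Z$.

\begin{proposition}\label{Tangency}
Let $S$ be the set of finite points in the projection of $\WF(\bu)$ to the coordinates in $\la$. Let $z^0\in S$, with $z^0_\tau\in(\frac12,2)$, have a neighborhood in $\R^\la$ that is disjoint from $\WF(\br)$. Let $\varphi$ be a smooth real function on $\R^\la$ whose restriction to $S$ has a local maximum at $z^0$. Then $\nabla\varphi(z^0)\cdot\zeta=0$ for some $\zeta\in F_\la(z^0)$.
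\end{proposition}

\begin{proof}
Subtracting $\varphi(z^0)+|z-z^0|^2$, we may assume that $\varphi(z^0)=0$ and that the maximum is strict. Let $\lambda=\nabla\varphi(z^0)$, and suppose the conclusion fails. The sets $F_{\la,\eps}(z^0)$ are compact and convex, and decrease to $F_\la(z^0)$. So there are $c,\eps_0>0$ such that
\begin{equation}\label{Sign}
\Big|\sum_a\lambda_aJ_a(v)\Big|\ge c\|\bv\|^2\quad\text{for every $\eps_0$-packet at }z^0 .
\end{equation}
This includes the case where there are no such packets.

Let $\eps\le\eps_0$, to be fixed below. Let $B$ be a ball about $z^0$, disjoint from $\WF(\br)$ and of radius less than $\eps/10$, such that $|\nabla\varphi-\lambda|<\eps$ on $B$ and $\varphi<0$ on $S\cap\overline B\setminus\{z^0\}$. Let $B'$ be the open ball of half the radius, and let $\psi\in C_c^\infty(B)$ equal $1$ on $B'$. Choose $\delta_0>0$ so that $\varphi\le-\delta_0$ on $S\cap\overline B\setminus B'$. Then
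\begin{equation*}
O=\{z\in B:\varphi(z)>-\delta_0\}
\end{equation*}
is a neighborhood of $z^0$, and $S\cap O\subset B'$. We show that if $\bu=O(h^s)$ on $O$, then $\bu=O(h^{s+1/4})$ on $O$. By induction this contradicts $z^0\in S$.

Let $\chi_1(x)=e^{-1/x}$ for $x>0$ and $\chi_1(x)=0$ otherwise, and let $\chi(x)=\int_0^x\chi_1^2$. For $0<\delta<\delta_0$ put
\begin{equation*}
b=\psi^2\chi(\varphi+\delta),\qquad\beta=\psi\,\chi_1(\varphi+\delta),\qquad\bv=\Op(\beta)\bu .
\end{equation*}
Both symbols are supported in $O$. We have $\partial_ab=\beta^2\partial_a\varphi$, up to a term supported in $O\setminus B'$, where $\bu=O(h^\infty)$. Equation \eqref{Weak} with $\bw=\Op(b)\bu$ gives
\begin{equation*}
\ip{(\Op(b)^*G-G\Op(b))\bu}{\bu}=2i\operatorname{Im}\ip{\br}{\Op(b)\bu}=O(h^\infty).
\end{equation*}
By Lemma~\ref{Calculus}$(iv)$ and Corollary~\ref{Estimates}$(i)$, it follows that
\begin{equation*}
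\sum_a\ip{G_a\Op(\beta^2\partial_a\varphi)\bu}{\bu}=O(h^{2s+1}).
\end{equation*}
Write $\partial_a\varphi=\lambda_a+e_a$. By Corollary~\ref{Estimates}$(ii)$ and the symmetry of $G_a$,
\begin{equation*}
\sum_a\lambda_aJ_a(v)=-\sum_a\ip{\Op(e_a\beta)\bu}{G_a\bv}+O(h^{2s+1}).
\end{equation*}
By Corollary~\ref{Estimates}$(iii)$, $\|\Op(e_a\beta)\bu\|\le\eps\|\bv\|+O(h^{s+1/2})$. The same estimate applies to the powers of $A_\tau$ that occur in $G_a$, and gives $\|G_a\bv\|\le C_0\|\bv\|+O(h^{s+1/2})$. Here $C_0$ depends only on the list.

If $\bv$ is an $\eps$-packet at $z^0$, then \eqref{Sign} yields
\begin{equation*}
c\|\bv\|^2\le|\la|\,C_0\,\eps\|\bv\|^2+O(h^{s+1/2})\|\bv\|+O(h^{2s+1}).
\end{equation*}
Fix $\eps$ so that $|\la|C_0\eps\le c/2$. This choice does not depend on $s$ or $\delta$. In both cases of Lemma~\ref{Dichotomy} we get $\|\bv\|=O(h^{s+1/2})$. By Corollary~\ref{Estimates}$(iv)$, $\bu=O(h^{s+1/4})$ on $B'\cap\{\varphi>-\delta\}$. As $\delta\uparrow\delta_0$ these sets exhaust $O\cap B'$, and the rest of $O$ is disjoint from $S$. This completes the induction.
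\end{proof}

\begin{proof}[Proof of Theorem~\ref{Semiclassical}]
Let $z^0$ be the given point. Its coordinates are finite, by Lemma~\ref{Finite}. Choose a list $\la_0$ and an open ball $B\subset\R^{\la_0}$ about $z^0$, such that $\overline B$ is disjoint from $\WF(\br)$ and $\tau\in(\frac12,2)$ on $\overline B$. Choose $t_1>0$ so small that a curve starting at $z^0$, whose $a$-component has speed at most $C_a$ for $a\in\la_0$, stays in the concentric ball of half the radius for time $t_1$.

Let $\la\supset\la_0$, and let $S\subset\R^\la$ be the projection of the part of $\WF(\bu)$ over $\overline B$. It is compact, by Lemma~\ref{Finite}. For small $\delta>0$ we construct points $z^i\in\R^\la$, starting from the projection of $z^0$. Given $z^i$, let $\hat z^i$ be a nearest point of $S$. If $\hat z^i$ lies over $B$, then Proposition~\ref{Tangency} with $\varphi=-|\cdot-z^i|^2$ provides $\zeta^i\in F_\la(\hat z^i)$ orthogonal to $z^i-\hat z^i$. Set $z^{i+1}=z^i+\delta\zeta^i$. Then
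\begin{equation*}
\dist(z^{i+1},S)^2\le|z^{i+1}-\hat z^i|^2\le\dist(z^i,S)^2+C\delta^2 .
\end{equation*}
So $\dist(z^i,S)^2\le Ct_1\delta$ for $i\delta\le t_1$. If $\delta$ is small, the points $\hat z^i$ therefore stay over $B$, and the construction continues up to time $t_1$. The same works backward, with $-\delta$ in place of $\delta$.

As $\delta\to0$, a subsequence of the resulting polygons converges uniformly to a solution of $\dot z\in F_\la(z)$ on $[-t_1,t_1]$. This solution lies in $S$ and passes through the projection of $z^0$. Along it, $\tau=1$ and $t$ increases with unit speed.

Now consider all curves $[-t_1,t_1]\to\R^\Obs$ through $z^0$ whose $a$-component is $C_a$-Lipschitz for every $a$. They form a compact space in the topology of uniform convergence of each component. For each list $\la\supset\la_0$, the curves whose projection to $\R^\la$ is a solution lying in $S$ form a closed subset. We have just shown that it is nonempty, since the remaining components may be taken constant. These subsets decrease as $\la$ increases, so they have a common element. It is the graph of a ray. All its finite projections lie in the projections of the compact set $\WF(\bu)$, so it lies in $\WF(\bu)$.

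Finally, extend this ray maximally within $\WF(\bu)$, stopping if it meets $\WF(\br)$. If its interval of definition has a finite end, the ray has a limit there, because each observable is Lipschitz along it. The limit belongs to $\WF(\bu)$. If it did not belong to $\WF(\br)$, the construction above would extend the ray further.
\end{proof}

\end{document}
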